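\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{qtn}{Question}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}

\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}

\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\Del}{\Delta}
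\newcommand{\ep}{\epsilon}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\Sig}{\Sigma}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}

\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\sg}[1]{\langle #1 \rangle^+}

\title{Undecidable semigroup problems in\\ Hilbert modular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The identity problem asks whether some nonempty product of finitely many given matrices is the identity. It is decidable in $\SL_2(\bbZ)$, and Bell and Potapov proved that it is undecidable in $\SL_4(\bbZ)$. We show that it is undecidable in every Hilbert modular group, and more generally in every finite index subgroup of $\SL_2$ over a ring of $S$-integers with infinitely many units. The same holds for the group problem, for semigroup membership, and for deciding whether a finite set generates the whole group as a semigroup. It follows that the identity problem is undecidable in every irreducible nonuniform lattice in a product of two or more noncompact adjoint simple Lie groups. We also show that no algorithm decides whether a finitely generated subsemigroup of $\SL_2(\bbR)$ with algebraic entries contains an elliptic element.
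\end{abstract}

%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:Intro}
%%%%%%%%%%%%%%%%%%%%

A finite subset $\Sig$ of a group generates a semigroup $\sg{\Sig}$, the set of nonempty products of elements of $\Sig$. The \emph{membership problem} asks whether a given element lies in $\sg{\Sig}$, the \emph{identity problem} asks whether the identity does, and the \emph{group problem} asks whether $\sg{\Sig}$ is a group. For matrices, the first goes back to Markov and the other two to Choffrut and Karhum\"aki \cite{CK}. See Dong's survey \cite{Dong} for their history.

All three problems are decidable in $\SL_2(\bbZ)$ \cite{CK}, and membership is decidable for nonsingular $2 \times 2$ integer matrices \cite{PS}. Bodart and Dong \cite{BD} solved the identity and group problems in every virtually solvable matrix group over a number field. In the other direction, Bell and Potapov \cite{BP} proved that the identity problem is undecidable in $\SL_4(\bbZ)$. Their proof takes place in a product of two free groups, and not even a product of two free monoids of rank two embeds in the complex $2 \times 2$ matrices \cite{CHK}. All three problems are recorded as open for $\GL_2(\bbQ)$ in \cite[\S 3.1]{Dong}; see \cite{CCZ, DPS} for partial results. The closest earlier work we know of is the recent theorem of Quartz, Shevchenko, De Sterck, and Liu \cite{QSDL} that mortality is undecidable for $2 \times 2$ integer matrices. That problem asks for a product carrying one given line to another, rather than for a prescribed product.

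In this paper we show that all three problems are undecidable for $2 \times 2$ matrices of determinant one over a ring of $S$-integers, as soon as the ring has a unit of infinite order. Let $K$ be a number field, $S$ a finite set of places of $K$ that includes the archimedean ones, and $\calO_S$ the ring of $S$-integers. Its unit group is infinite exactly when $|S| \ge 2$. This excludes only $\bbZ$ and the rings of integers of imaginary quadratic fields.

\begin{thma}
Suppose that $|S| \ge 2$, and let $\Gam$ be a finite index subgroup of $\SL_2(\calO_S)$. There are a nonrecursive set $\calH \subset \bbN$ and a computable sequence of finite subsets $\Sig_n \subset \Gam$, of bounded cardinality, with the following two properties:
\begin{enumerate}
\item If $n \in \calH$, then $\sg{\Sig_n} = \Gam$.
\item If $n \notin \calH$, then $\sg{\Sig_n}$ contains no upper-triangular matrix.
\end{enumerate}
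In particular, the identity, group, and membership problems are undecidable in $\Gam$, as is the problem of whether a finite set generates $\Gam$ as a semigroup.
\end{thma}

The theorem applies to the Hilbert modular group of any totally real field other than $\bbQ$, for example $\SL_2(\bbZ[\sqrt{2}])$, and to $\SL_2(\bbZ[1/p])$ for any prime $p$.

The proof occupies \S\S\ref{sec:Graphs}--\ref{sec:Proofs}. A small unit $x$ allows upper-triangular matrices to write the digits of a number in base $1/x$, and their inverses to read digits. Between writing and reading we apply one M\"obius transformation that is not affine. Its quadratic term superimposes two shifted copies of the written word, which is enough for a finite automaton to check a Turing machine computation. If no computation passes the check, we obtain a ping-pong set on the projective line. If one does, we continue reading digits until the product has finite order. This is possible because $x$ has finite order modulo every nonzero element of $\calO_S$.

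The unit is needed at every step, and the argument says nothing about the one remaining family of rings.

\begin{qtn}
Is the identity problem decidable in the Bianchi groups?
\end{qtn}

Since Theorem~A holds for all finite index subgroups, it passes to other arithmetic groups.

\begin{thmb}
The identity, group, and membership problems are undecidable in each of the following groups:
\begin{enumerate}
\item any $S$-arithmetic subgroup of a connected, semisimple, isotropic algebraic group over $K$, where $|S| \ge 2$;
\item any irreducible nonuniform lattice in a product of two or more connected noncompact simple Lie groups with trivial center.
\end{enumerate}
\end{thmb}

Our last result concerns dynamics on the circle. Recall that $g \in \SL_2(\bbR)$ is \emph{elliptic} if its trace lies in $(-2, 2)$. The tuples of matrices that have an elliptic product form the elliptic locus studied by Avila, Bochi, and Yoccoz \cite{ABY}. We will show that this locus cannot be recognized.

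\begin{thmc}
Let $\Gam$ be as in Theorem~A, and suppose that $K \subset \bbR$. No algorithm decides, given a finite set $\Sig \subset \Gam$, whether $\sg{\Sig}$ contains an elliptic element. No algorithm decides whether $\sg{\Sig}$ is dense in $\SL_2(\bbR)$.
\end{thmc}

Our construction depends on unipotent elements, and its ping-pong set is not preserved by the inverses of the generators. We therefore leave the following unanswered.

\begin{qtn}
Is the identity problem undecidable in irreducible cocompact lattices in $\SL_2(\bbR) \times \SL_2(\bbR)$? Can one decide whether a finite set generates a Hilbert modular group as a group?
\end{qtn}

%%%%%%%%%%%%%%%%%%%%
\section{Notation and standard facts}\label{sec:Facts}
%%%%%%%%%%%%%%%%%%%%

Fix $K$, $S$, and $\Gam$ as in Theorem~A. Choose an archimedean place $v$, regard $K$ as a subfield of $K_v \subseteq \bbC$, and write $|\cdot|$ for the usual absolute value. The set $S^\prime = S \smallsetminus \{v\}$ is nonempty. For $w \in S^\prime$ we use an absolute value $|\cdot|_w$ that satisfies the triangle inequality. Matrices act on $\bbP^1 = K_v \cup \{\infty\}$ by M\"obius transformations. It is convenient to allow determinant $-1$, so we set
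\[
\wt{\Gam} = \{ g \in \GL_2(\calO_S) : \det(g) = \pm 1 \}.
\]
This group contains $\Gam$ with finite index.

\begin{lem}\label{lem:Standard}
The following hold.
\begin{enumerate}
\item There is a unit $\ep$ of $\calO_S$ with $|\ep| > 1$ and $|\ep|_w < 1$ for all $w \in S^\prime$.
\item The ring $\calO_S$ is dense in $K_v$, and its quotient by any nonzero ideal is finite. A subset of $\calO_S$ that is bounded at every place of $S$ is finite.
\item The group $\Gam$ is finitely generated and dense in $\SL_2(K_v)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Dirichlet's $S$-unit theorem, the logarithms of units form a lattice in the hyperplane of $\bbR^S$ defined by the product formula. A lattice meets every nonempty open cone, which gives (1). The density in (2) is the strong approximation theorem, which applies because $S^\prime \neq \emptyset$, and the two finiteness statements are classical. For finite generation of $S$-arithmetic subgroups of semisimple groups, see \cite[Ch.~5]{PR}. Elementary matrices generate $\SL_2(K_v)$, so $\SL_2(\calO_S)$ is dense by (2). The closure of $\Gam$ then has finite index in the connected group $\SL_2(K_v)$, hence equals it.
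\end{proof}

Let $N$ be a large positive integer, to be fixed in \S\ref{ssec:Digits}, and put
\[
z = \ep^{2N}, \qquad x = z^{-1}.
\]
We will use the following elements of $\wt{\Gam}$, where $d \in \calO_S$:
\[
W_d = \begin{pmatrix} \ep^{-N} & d \ep^N \\ 0 & \ep^N \end{pmatrix}, \quad
R = \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \quad
J = \begin{pmatrix} 0 & -1 \\ 1 & 0 \end{pmatrix}, \quad
F = W_1^{-1} R W_1.
\]
They act by
\[
W_d(\xi) = d + x \xi, \quad R(\xi) = \frac{1}{\xi}, \quad J(\xi) = -\frac{1}{\xi}, \quad F(\xi) = \frac{-\xi}{1 + x \xi}.
\]

For a word $a = a_0 \cdots a_{m-1}$ with letters in $\calO_S$, define the polynomial $a(X) = \sum a_i X^i$ and the matrix $W_a = W_{a_0} \cdots W_{a_{m-1}}$. Then
\begin{equation}\label{eq:WriteRead}
W_a(\xi) = a(x) + x^m \xi, \qquad W_a^{-1}(\xi) = z^m \big(\xi - a(x)\big).
\end{equation}
Thus $W_a$ writes the digits of $a$, starting from the last, and $W_a^{-1}$ reads them, starting from the first. We use the usual notation $^*$ and $^+$ for regular expressions.

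A \emph{labeled graph} is a finite directed graph, with loops and multiple edges allowed, whose edges are labeled by elements of $\wt{\Gam}$. If the successive edges of a directed path have labels $g_1, \dots, g_l$, the \emph{label} of the path is $g_l \cdots g_1$.

%%%%%%%%%%%%%%%%%%%%
\section{From labeled graphs to semigroups}\label{sec:Graphs}
%%%%%%%%%%%%%%%%%%%%

In this section we reduce Theorem~A to a statement about paths in a labeled graph. Recording the vertices of a graph by conjugating elements is a standard way to pass from rational subsets to submonoids; see Lohrey and Steinberg \cite{LS}, where the ambient group splits. Here the conjugating elements are supplied by density, and ping-pong on $\bbP^1$ replaces the splitting.

\begin{prop}\label{prop:Graphs}
Fix a finite set of vertices and a nonempty open set $Z \subset \bbP^1$. From a labeled graph $\calG$ on these vertices, with at least one edge, one can compute a finite set $\Sig \subset \Gam$ with the following properties:
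\begin{enumerate}
\item If some nonempty closed path in $\calG$ has a label of finite order, then $\sg{\Sig} = \Gam$.
\item If $g(Z) \cap Z = \emptyset$ for the label $g$ of every nonempty path in $\calG$, then there is a nonempty bounded set $\Omega \subset K_v$ such that $\sig(\Omega \cup \{\infty\}) \subseteq \Omega$ for all $\sig \in \sg{\Sig}$.
\end{enumerate}
The cardinality of $\Sig$ is at most a constant times the number of edges.
\end{prop}

\begin{proof}
Let $\wt{\calG}$ be the following finite cover of $\calG$. Its vertices are the pairs $(s, \Gam c)$, where $s$ is a vertex of $\calG$ and $\Gam c$ is a coset of $\Gam$ in $\wt{\Gam}$. An edge $s \to s^\prime$ labeled $g$ lifts to edges $(s, \Gam c) \to (s^\prime, \Gam c g^{-1})$ with the same label.

Choose a finite symmetric generating set $\Phi$ of $\Gam$ that does not contain $\pm \Id$. Each element of $\Phi$ fixes at most two points of $\bbP^1$. Taking small disks about points in general position, we find pairwise disjoint bounded open disks $V_p \subset K_v$, indexed by the vertices $p$ of $\wt{\calG}$, such that
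\begin{equation}\label{eq:Disks}
\gam(V_{p^\prime}) \cap V_p = \emptyset \quad \text{for all $\gam \in \Phi$ and all $p, p^\prime$.}
\end{equation}
For $p = (s, \Gam c)$, the set $c(\bbP^1 \smallsetminus Z)$ is compact and is not all of $\bbP^1$. The elements of $\SL_2(K_v)$ that map it into $V_p$ therefore form a nonempty open set. Since $\Gam$ is dense, we can choose $h_p \in \Gam c$ with
\begin{equation}\label{eq:Frames}
h_p(\bbP^1 \smallsetminus Z) \subseteq V_p.
\end{equation}
None of these choices depends on the edges of $\calG$.

For an edge $e : p \to p^\prime$ of $\wt{\calG}$ with label $g$, set $t_e = h_{p^\prime} g h_p^{-1}$. This lies in $\Gam$ by the definition of $\wt{\calG}$. Let $\Sig$ consist of the elements
\[
t_e \quad \text{and} \quad t_e \gam t_e,
\]
where $e$ runs over the edges of $\wt{\calG}$ and $\gam$ over $\Phi$.

Under the hypothesis of (1), repeating the closed path gives one with label $\Id$. It lifts to a closed path $e_1, \dots, e_l$ in $\wt{\calG}$, and $t_{e_l} \cdots t_{e_1} = \Id$. Hence $\sg{\Sig}$ contains $t_{e_1}^{-1}$. It then contains every $\gam \in \Phi$, so it equals $\Gam$.

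Now assume the hypothesis of (2). Let $\Omega_p$ be the union of the sets $h_p g(Z)$, where $g$ runs over the labels of nonempty paths in $\wt{\calG}$ that end at $p$. Then $\Omega_p \subseteq V_p$ by \eqref{eq:Frames}, so $\Omega = \bigcup \Omega_p$ is nonempty and bounded.

Consider an edge $e : p \to p^\prime$ with label $g$. By definition, $t_e(\Omega_p) \subseteq \Omega_{p^\prime}$. Moreover $h_p^{-1}$ maps the complement of $V_p$ into $Z$, so
\begin{equation}\label{eq:Restart}
t_e(\bbP^1 \smallsetminus V_p) \subseteq h_{p^\prime} g(Z) \subseteq \Omega_{p^\prime}.
\end{equation}
Every point of $\Omega \cup \{\infty\}$ lies either in $\Omega_p$ or outside $V_p$. Thus $t_e$ maps $\Omega \cup \{\infty\}$ into $\Omega_{p^\prime} \subseteq V_{p^\prime}$. By \eqref{eq:Disks} and \eqref{eq:Restart}, so does $t_e \gam t_e$. This proves (2) for the generators, and hence for their products.
\end{proof}

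%%%%%%%%%%%%%%%%%%%%
\section{The graph of a Turing machine}\label{sec:Machine}
%%%%%%%%%%%%%%%%%%%%

We now construct the set $\calH$ and a sequence of labeled graphs $\calG_n$ to which Proposition~\ref{prop:Graphs} will be applied.

\subsection{Comparing a word with its shift}\label{ssec:Shift}

Let $\Del$ be a finite alphabet that does not contain the symbol $0$. A word over $(\Del \cup \{0\})^2$ has two \emph{tracks}, its projections to the two coordinates. For $c \in \Del^+$ and $k \ge 1$, let $[c, k]$ be the word with first track $c\, 0^k$ and second track $0^k c$. The next lemma is a form of the classical method of computation histories (e.g., see \cite{Hartmanis}).

\begin{lem}\label{lem:Shift}
There are a finite alphabet $\Del$, a regular language $\calR$ over $(\Del \cup \{0\})^2$, and a computable sequence of words $\iota_n \in \Del^+$ such that:
\begin{enumerate}
\item Every word in $\calR$ has first track in $\Del^+ 0^+$ and second track in $0^+ \Del^+$.
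\item The set
\[
\calH = \{ n \in \bbN : [c, k] \in \calR \text{ for some $c \in \Del^* \iota_n$ and some $k \ge 1$} \}
\]
is not recursive.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a Turing machine whose tape is infinite only to the left and whose halting problem on unary inputs is undecidable. Write a configuration as a finite word of tape symbols, exactly one of which is marked with a state. We may assume that the initial configurations on input $n$ are the words in $\mathtt{b}^* \iota_n$, where $\iota_n = \mathtt{s} \mathtt{i}^n$. Here $\mathtt{b}$ is the blank, $\mathtt{s}$ is the blank marked with the initial state, and $\mathtt{i}$ is the input symbol. Let $\Del$ consist of the tape symbols, the marked tape symbols, and a separator $\#$.

Define $\calR$ to be the set of concatenations of the following blocks, in this order:
\begin{itemize}
\item one block with first track $\# P$, for a halting configuration $P$, and zero second track;
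\item any number of blocks with tracks $\# P$ and $\# P^\prime$, where $P$ and $P^\prime$ are configurations of equal length and $P^\prime$ follows from $P$ in one step;
\item one block with zero first track and second track in $\# \mathtt{b}^* \mathtt{s} \mathtt{i}^*$.
\end{itemize}
One step of the machine changes at most two adjacent cells, so $\calR$ is regular. Statement (1) is clear.

Suppose that $[c, k] \in \calR$. Cutting $c$ at the separators shows that the second track of each block after the first is the first track of the preceding block. Therefore $c = \# P_T \cdots \# P_1 \# P_0$, where $P_0, \dots, P_T$ is a halting computation. Its input is $n$ exactly when $c$ ends in $\iota_n$. Conversely, a halting computation on input $n$, padded with blanks to a common length $k - 1$, gives such a word $c$. Thus $\calH$ is the halting set of the machine.
\end{proof}

\subsection{Digits and constants}\label{ssec:Digits}

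Adjoin two marker symbols to form $Y = \Del \cup \{\kappa_1, \kappa_2\}$. Call an integer polynomial in the symbols of $Y$ \emph{small} if its degree is at most three and its coefficients lie in $[-2, 2]$. We identify the symbols with the integers $5^{4^i}$ for $0 \le i < |Y|$. Distinct monomials of degree at most three become distinct powers of $5$. By uniqueness of balanced base five expansions,
\begin{equation}\label{eq:Small}
\text{distinct small polynomials have distinct values.}
\end{equation}

Let $\calE$ be the set of integers
\[
e = -y + q + 2 \kappa_1 \sig + 2 \kappa_2 \tau,
\]
where $y \in Y \cup \{0\}$, $q \in \{0, \kappa_1^2, 2 \kappa_1 \kappa_2, \kappa_2^2\}$, and $\sig, \tau \in \Del \cup \{0\}$. By \eqref{eq:Small}, the formula $\pi(e) = (\sig, \tau)$ gives a well-defined map on $\calE$, which we extend to words letter by letter. The words to be written and the words to be read form the regular languages
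\begin{align*}
\calW_n &= 0^* \kappa_1\, 0^* \kappa_2\, 0^+ \Del^* \iota_n\, 0^*, \\
\calL &= \{ e \in \calE^* : \pi(e) \in (0,0)^* \,\calR\, (0,0) \}.
\end{align*}

Choose an integer $C \ge 3$ such that the value of every small polynomial has absolute value at most $C - 1$. Set $M = 10 C$ and
\[
Z = \{ \xi \in K_v : |\xi - M| < 1 \}, \qquad Z^\prime = \{ \xi \in K_v : |\xi - 2M| < 1 \}.
\]

We now fix $N$, independently of $n$, so large that the following three conditions hold.
\begin{itemize}
\item We have $|z| \ge 6M$, and $|z|_w \le 1/2$ for all $w \in S^\prime$.
\item The error terms in \eqref{eq:Agree} and \eqref{eq:Disagree} below have absolute value at most $1/2$. Their implied constants depend only on $C$.
\item For every $w \in S^\prime$ and every finite sequence $d_1, d_2, \dots$ in $Y \cup \{0, 1\}$,
\begin{equation}\label{eq:OtherPlaces}
\Big| 2M + \sum_{i \ge 1} d_i z^i \Big|_w \ge \tfrac{1}{2} |2M|_w.
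\end{equation}
\end{itemize}

We need one more set of digits. Since $\calO_S$ is dense in $K_v$, there is a finite set $\calD_0 \subset \calO_S$, contained in the disk $|\xi| \le C$, that comes within $|x|$ of every point of this disk. Let $\rho_0$ be the maximum of $|d|_w$ over $d \in \calD_0$ and $w \in S^\prime$, and define
\begin{align*}
\rho &= \rho_0 + 1 + \max_{w \in S^\prime} \frac{2}{|2 M z^2|_w}, \\
\calD &= \{ d \in \calO_S : |d| \le C \text{ and } |d|_w \le \rho \text{ for all } w \in S^\prime \}.
\end{align*}
Then $\calD$ is finite and contains $\calD_0$.

\subsection{The graph}\label{ssec:Graph}

The graph $\calG_n$ has a writing part and a reading part. The \emph{writing part} is the path
\[
u_1 \xrightarrow{\ W_{\iota_n}\ } u_2 \xrightarrow{\ W_0\ } u_3 \xrightarrow{\ W_{\kappa_2}\ } u_4 \xrightarrow{\ W_{\kappa_1}\ } u_5,
\]
together with a loop labeled $W_0$ at each of $u_1, u_3, u_4, u_5$ and a loop labeled $W_\sig$ at $u_2$ for each $\sig \in \Del$. Within this part, the labels of the paths from $u_1$ to $u_5$ are the matrices $W_a$ with $a \in \calW_n$. A path in this part that ends at $u_5$ but starts anywhere has label $W_a$ for a prefix $a$ of a word in $\calW_n$.

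For the \emph{reading part}, take a nondeterministic finite automaton that accepts $\calL$ and reads one letter at each transition. The empty word is not in $\calL$, so we may assume that there is one initial state $u_6$, that there is one final state $u_7 \neq u_6$, and that no transition leaves $u_7$. Label each transition that reads $e \in \calE$ by $W_e^{-1}$.

To complete $\calG_n$, add:
\begin{itemize}
\item an edge $u_5 \to u_6$ labeled $F$;
\item a loop at $u_7$ labeled $W_d^{-1}$ for each $d \in \calD$;
\item an edge $u_7 \to u_1$ labeled $W_{2M} J$.
\end{itemize}
Only the label of the edge $u_1 \to u_2$ depends on $n$.

%%%%%%%%%%%%%%%%%%%%
\section{The action on $\bbP^1$}\label{sec:Action}
%%%%%%%%%%%%%%%%%%%%

Here we follow a point as a word is written, $F$ is applied, and another word is read. Paths may begin at any vertex, so we must allow the written word to be incomplete.

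Let $a = a_0 \cdots a_{m-1}$ be a prefix, possibly empty, of a word in $\calW_n$. Let $k_1$ and $k_2$ be the positions of $\kappa_1$ and $\kappa_2$ in $a$, and let $L$ be the position of its first letter from $\Del$. If one of these letters does not occur, the corresponding position is $\infty$. Split
\[
a(X) = \kappa(X) + s(X),
\]
where $\kappa(X)$ consists of the marker terms and $s(X) = \sum s_i X^i$ of the terms with coefficients in $\Del$. We put $s_i = 0$ unless $0 \le i < m$. Define
\begin{align*}
p(X) &= \sum p_i X^i = -a(X) + X \kappa(X)^2 + 2 X \kappa(X) s(X), \\
\mu &= \min \{ m,\ 2L + 1,\ 3 k_1 + 2 \}.
\end{align*}
Every $p_i$ belongs to $\calE$, and
\begin{equation}\label{eq:Tracks}
\pi(p_i) = (s_{i - 1 - k_1},\ s_{i - 1 - k_2}).
\end{equation}
The following lemma says that reading anything other than an initial segment of $p_0 \cdots p_{\mu - 1}$ sends the point far away.

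\begin{lem}\label{lem:Read}
Let $a$ be as above, let $\al \in Z \cup Z^\prime$, and let $e = e_0 \cdots e_{j-1}$ be a word over $\calE$, possibly empty. Set $\eta = W_e^{-1} F W_a(\al)$.
\begin{enumerate}
\item If $j \le \mu$ and $e = p_0 \cdots p_{j-1}$, then $\re(\eta) \le C$. If in addition $j < \mu$, then $|\eta| \le C$.
\item In all other cases, $|\eta| \ge 3M$.
\end{enumerate}
\end{lem}

\begin{proof}
All implied constants in this proof depend only on $C$; they come from summing geometric series with bounded coefficients and ratio $|x| \le 1/(6M)$. Let $\xi = W_a(\al) = a(x) + x^m \al$. Both $|\xi|$ and $|a(x)|$ are at most $3M$, so
\[
F(\xi) - F(a(x)) = \frac{-x^m \al}{(1 + x \xi)(1 + x\, a(x))} = -\al x^m + O(|x|^{m+1}).
\]
We also have the exact identity
\[
F(a(x)) = p(x) + x\, s(x)^2 - \frac{x^2 a(x)^3}{1 + x\, a(x)}.
\]
The second term is $s_L^2 x^{2L+1} + O(|x|^{2L+2})$, or zero if $L = \infty$. The fraction is $\kappa_1^3 x^{3k_1+2} + O(|x|^{3k_1+3})$, or zero if $k_1 = \infty$. It follows that
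\[
F(\xi) = \sum_{i = 0}^{\mu} f_i x^i + O(|x|^{\mu+1}).
\]
Here $f_i = p_i$ for $i < \mu$, while $f_\mu$ is obtained from $p_\mu$ by adding $s_L^2$ if $\mu = 2L+1$, subtracting $\kappa_1^3$ if $\mu = 3k_1+2$, and subtracting $\al$ if $\mu = m$.

We claim that $f_\mu$ is at distance at least one from $\calE$. If $\mu < m$, then $f_\mu$ is the value of a small polynomial involving the monomial $s_L^2$ or $\kappa_1^3$. By \eqref{eq:Small} it is an integer outside $\calE$. If $\mu = m$, the distance is at least $|\al| - 2C \ge 1$. This proves the claim.

In case (1), Equation~\eqref{eq:WriteRead} gives
\begin{equation}\label{eq:Agree}
\eta = f_j + O(|x|).
\end{equation}
The number $f_j$ is the value of a small polynomial, minus $\al$ in the case $j = \mu = m$. Since $\re(\al) > 0$, both assertions of (1) follow.

In case (2), there is an index $i < j$ with $i \le \mu$ and $e_i \neq f_i$. When $j > \mu$, this is a consequence of the claim. Take the least such $i$. Then $|f_i - e_i| \ge 1$ and
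\begin{equation}\label{eq:Disagree}
\eta = z^{j-i} \big( f_i - e_i + O(|x|) \big).
\end{equation}
Hence $|\eta| \ge |z|/2 \ge 3M$.
\end{proof}

\begin{lem}\label{lem:Accept}
If $p_0 \cdots p_{j-1} \in \calL$ for some $j \le \mu$, then $n \in \calH$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Shift}(1), the first track of $\pi(p_0 \cdots p_{j-1})$ lies in $0^* \Del^+ 0^+$ and the second lies in $0^* \Del^+ 0$. In particular $k_1$, $k_2$, and $L$ are finite.

The letters of $a$ that belong to $\Del$ form a single block $c$. By \eqref{eq:Tracks}, each track displays the sequence $(s_i)$ with a delay, and only indices $i < j \le m$ are displayed. On both tracks the nonzero letters are followed by a zero. Therefore both tracks display all of $c$, and $c$ is followed by a zero in $a$. Since $a$ is a prefix of a word in $\calW_n$, this forces $c \in \Del^* \iota_n$.

The delays differ by $k = k_2 - k_1 \ge 1$. Deleting the initial and final letters $(0,0)$ from $\pi(p_0 \cdots p_{j-1})$ thus leaves $[c, k]$, and so $[c, k] \in \calR$.
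\end{proof}

We can now treat the inputs on which the machine does not halt.

\begin{prop}\label{prop:NoHalt}
If $n \notin \calH$, then $g(Z) \cap Z = \emptyset$ for the label $g$ of every nonempty path in $\calG_n$.
\end{prop}

\begin{proof}
The inequality $|z| \ge 6M$ gives three estimates for $\xi \in K_v$:
\begin{enumerate}
\item[(a)] If $|\xi| \le 3M$ and $d \in Y \cup \{0\}$, then $|W_d(\xi)| \le C$.
\item[(b)] If $|\xi| \ge M - 1$ and $d \in \calE \cup \calD$, then $|W_d^{-1}(\xi)| \ge 3M$.
\item[(c)] If $|\xi| \ge M - 1$, then $W_{2M} J(\xi) = 2M - x/\xi$ lies in $Z^\prime$.
\end{enumerate}
In each case the image lies outside $Z$. Start with a point of $Z$ and apply the labels of the edges of a path one at a time.

Suppose first that we are at a vertex of the writing part with a point $\al \in Z \cup Z^\prime$. By (a), the point lies outside $Z$ after each writing edge. If the path then crosses the edge labeled $F$ and follows edges of the reading part, the point has the form $\eta$ in Lemma~\ref{lem:Read}. In either case of that lemma, $\eta \notin Z$.

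If the path reaches $u_7$, then the word that was read belongs to $\calL$. Since $n \notin \calH$, Lemma~\ref{lem:Accept} rules out case (1) of Lemma~\ref{lem:Read}, so $|\eta| \ge 3M$. By (b), this inequality persists along the loops at $u_7$. If the path leaves $u_7$, it arrives at $u_1$ with a point of $Z^\prime$ by (c), and the argument repeats.

It remains to consider a path that starts in the reading part, possibly at $u_7$. By (b), the point has absolute value at least $3M$ after every edge that precedes the first use of the edge $u_7 \to u_1$. By (c), that edge sends the point into $Z^\prime$, and we are in the situation already considered.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Closing up a halting computation}\label{sec:Close}
%%%%%%%%%%%%%%%%%%%%

A halting computation determines the leading digits of a reciprocal. We now complete these digits to an exact relation. The relation is a form of the classical identity between elementary and diagonal matrices that underlies the Dennis--Stein symbols \cite{DS}. The use of the order of a unit modulo an ideal is familiar from work on elementary generation of $\SL_2(\calO_S)$ (e.g., see \cite{MRS}). We give a direct argument.

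\begin{prop}\label{prop:Halt}
If $n \in \calH$, then $\calG_n$ has a nonempty closed path whose label has finite order.
\end{prop}

\begin{proof}
Choose $c \in \Del^* \iota_n$ and $k \ge 1$ with $[c, k] \in \calR$, and let $t$ be the length of $c$. Set
\[
k_1 = 2k + 2t + 3, \quad k_2 = k_1 + k, \quad L = k_2 + t + 2, \quad m = 2L + 1.
\]
Let $a \in \calW_n$ be the word of length $m$ with $\kappa_1$ in position $k_1$, with $\kappa_2$ in position $k_2$, with $c$ starting in position $L$, and with zeros elsewhere. In the notation of \S\ref{sec:Action}, we have $\mu = m = 2L + 1 = 3k_1 + 2$. Put $j = 2L$ and $e = p_0 \cdots p_{j-1}$. Equation~\eqref{eq:Tracks} gives
\[
\pi(e) = (0,0)^{k_1 + L + 1}\, [c, k]\, (0,0),
\]
so $e \in \calL$. By Lemma~\ref{lem:Read}(1), the point $\eta_j = W_e^{-1} F W_a(2M)$ of $K$ satisfies $|\eta_j| \le C$.

For $i \ge j$, inductively choose $d_i \in \calD_0$ with $|\eta_i - d_i| \le |x|$, and define
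\[
\eta_{i+1} = W_{d_i}^{-1}(\eta_i) = z (\eta_i - d_i).
\]
Then $|\eta_i| \le 1$ for $i > j$. For $w \in S^\prime$ we have $|\eta_{i+1}|_w \le \frac{1}{2}(|\eta_i|_w + \rho_0)$, so
\begin{equation}\label{eq:Eventually}
|\eta_i|_w \le \rho_0 + 1 \quad \text{for all $w \in S^\prime$ and all large $i$.}
\end{equation}

Let $\wh{a}$ be the word of length $\ell = m + 2$ obtained by placing the letter $1$ before $a$ and the letter $2M$ after it. Set $A = z^\ell\, \wh{a}(x) \in \calO_S$. Since $|\wh{a}(x)| \ge 1/2$, we have $|A| \ge 1$. Moreover, $A/z$ is a sum of the kind in \eqref{eq:OtherPlaces}, so
\begin{equation}\label{eq:LowerA}
|zA|_w \ge \tfrac{1}{2} |2 M z^2|_w \quad \text{for all $w \in S^\prime$.}
\end{equation}
From $F = W_1^{-1} R W_1$ we get $F W_a(2M) = z^{\ell + 1}/A - z$. Each letter that is read subtracts an element of $\calO_S$ and then multiplies by $z$. Therefore
\begin{equation}\label{eq:Congruence}
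\eta_i \in \frac{z^{\ell + i + 1}}{A} + \calO_S \quad \text{for all $i \ge j$.}
\end{equation}

The element $z$ is a unit in the finite ring $\calO_S / A \calO_S$. We can thus choose $r > j$ such that \eqref{eq:Eventually} holds for $i = r$ and $z^{\ell + r + 2} \equiv 1 \pmod{A}$. Define
\[
d_* = \eta_r - \frac{1}{zA}.
\]
Then $d_* \in \calO_S$ by \eqref{eq:Congruence}, and $|d_*| \le 2 \le C$. By \eqref{eq:Eventually} and \eqref{eq:LowerA}, we also have $|d_*|_w \le \rho$ for $w \in S^\prime$. Hence $d_* \in \calD$.

Let $b$ be the word $e\, d_j \cdots d_{r-1} d_*$. There is a closed path at $u_1$ that writes $a$, applies $F$, reads $e$, reads the remaining letters of $b$ along loops at $u_7$, and returns to $u_1$. Its label $W_{2M} J W_b^{-1} F W_a$ is conjugate to $JB$, where
\[
B = W_b^{-1} F W_a W_{2M} = W_b^{-1} W_1^{-1} R\, W_{\wh{a}}.
\]
The first expression gives $B(0) = z(\eta_r - d_*) = 1/A$. The second gives $B(-A) = \infty$, because $W_{\wh{a}}(-A) = 0$. Thus $JB$ interchanges the distinct points $0$ and $-A$. A M\"obius transformation that interchanges two points is an involution. Therefore $(JB)^2$ is a scalar matrix of determinant one, and $(JB)^4 = \Id$.
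\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main theorems}\label{sec:Proofs}
%%%%%%%%%%%%%%%%%%%%

\subsection{Proof of Theorem~A}

Let $\calH$ be the set from Lemma~\ref{lem:Shift}. The graphs $\calG_n$ are computable from $n$ and all have the same vertices and edges. Apply Proposition~\ref{prop:Graphs}, with the set $Z$ from \S\ref{ssec:Digits}, to obtain a computable sequence of sets $\Sig_n \subset \Gam$ of bounded cardinality.

If $n \in \calH$, then $\sg{\Sig_n} = \Gam$ by Propositions~\ref{prop:Halt} and~\ref{prop:Graphs}(1). If $n \notin \calH$, then Propositions~\ref{prop:NoHalt} and~\ref{prop:Graphs}(2) show that no element of $\sg{\Sig_n}$ fixes $\infty$, which means that none is upper-triangular. In this case $\sg{\Sig_n}$ does not contain $\Id$, so it is not a group. An algorithm for any of the four problems in the theorem would therefore decide membership in $\calH$. \qed

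\begin{rem}
Fix $\sig \in \Sig_n$, and adjoin to $\Sig_n$ the rank one matrix $\sig \left(\begin{smallmatrix} 0 & 1 \\ 0 & 0 \end{smallmatrix}\right)$. The resulting semigroup contains the zero matrix if and only if $g \sig$ is upper-triangular for some $g \in \sg{\Sig_n} \cup \{\Id\}$, and this happens exactly when $n \in \calH$. Taking $\calO_S = \bbZ[1/2]$ and clearing denominators recovers the undecidability of mortality proved in \cite{QSDL}.
\end{rem}

\subsection{Proof of Theorem~B}

Let $\mathbf{G}$ be a connected, semisimple, isotropic group over $K$, and let $\Lam < \mathbf{G}(K)$ be $S$-arithmetic. The Lie algebra of $\mathbf{G}$ contains a nonzero nilpotent element defined over $K$. The Jacobson--Morozov theorem then gives a $K$-homomorphism $\varphi : \SL_2 \to \mathbf{G}$ with kernel contained in $\{\pm \Id\}$. The group
\[
\Gam = \SL_2(\calO_S) \cap \varphi^{-1}(\Lam)
\]
has finite index in $\SL_2(\calO_S)$, so Theorem~A provides sets $\Sig_n \subset \Gam$. If $n \in \calH$, then $\sg{\varphi(\Sig_n)}$ is the group $\varphi(\Gam)$. If $n \notin \calH$, then $\sg{\Sig_n}$ contains neither $\Id$ nor $-\Id$, so $\sg{\varphi(\Sig_n)}$ does not contain the identity. This proves (1).

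Now let $\Lam$ be a lattice as in (2). Margulis's arithmeticity theorem \cite[Ch.~IX]{Margulis} says that $\Lam$ is commensurable with an arithmetic subgroup of an absolutely simple adjoint group $\mathbf{G}$ over a number field $K$. The simple factors of the ambient Lie group correspond to the archimedean places at which $\mathbf{G}$ is noncompact, so $K$ has at least two archimedean places. Since $\Lam$ is nonuniform, $\mathbf{G}$ is isotropic over $K$ by Godement's criterion \cite[Ch.~4]{PR}. Thus (1) applies to a finite index subgroup of $\Lam$, and the three problems are undecidable in $\Lam$ as well. It makes no difference whether elements are given as matrices or as words in fixed generators, since a word representing a given matrix can be found by enumeration. \qed

\subsection{Proof of Theorem~C}

Take $v$ to be the given real place. If $n \in \calH$, then $\sg{\Sig_n} = \Gam$ is dense in $\SL_2(\bbR)$ by Lemma~\ref{lem:Standard}. It therefore meets the nonempty open set of elliptic elements.

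If $n \notin \calH$, then $\sg{\Sig_n}$ does not contain $\Id$, so it has no element of finite order. It also maps a nonempty bounded set $\Omega \subset \bbR$ into itself, whereas every forward orbit of an elliptic element of infinite order is dense in $\bbP^1$. Hence $\sg{\Sig_n}$ contains no elliptic element, and in particular it is not dense. Each of the two properties in the theorem thus holds for $\Sig_n$ exactly when $n \in \calH$. \qed

%%%%%%%%%%%%%%%%%%%%
\end{document}
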